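\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\rd}{\mathrm d}\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{corollaryintro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{definitionintro}{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Arithmetic finiteness of hypersurfaces away from exact forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
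We prove the Shafarevich conjecture for hypersurfaces of any degree and dimension outside arbitrary neighbourhoods of a closed subset of the GIT boundary, which consists of very singular forms. This subset can be nonempty, so the full conjecture remains open. As applications we get unconditional finiteness for sums of few powers of linear forms and for general linear systems of large dimension. The proof combines the subspace theorem with the residue pairing on Milnor fibres.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we bound the height of a hypersurface with good reduction in terms of its distance to a small subset of the boundary of the moduli space. No assumption is made on the Hodge level, on the monodromy or on Galois representations.

\subsection{Hypersurfaces with good reduction}
Fix integers $n,d\ge3$, a number field $K$ and a finite set of places $\Sigma$ containing the archimedean ones. Let $V$ be the space of forms of degree $d$ in $n$ variables and $\Delta$ the discriminant. A hypersurface of degree $d$ in $\bbP^{n-1}_K$ has \emph{good reduction} if it has an equation $f\in V(\cO_{K,\Sigma})$ such that $\Delta(f)$ is a unit.

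Javanpeykar and Loughran \cite{JL17} conjectured that there are only finitely many such hypersurfaces up to projective equivalence. They showed that it does not matter whether equivalence is taken over $K$ or over $\bar K$. The analogue for binary forms is due to Birch and Merriman \cite{BM72}. The conjecture is known for plane curves \cite{Fal83}, for quartic surfaces and cubic fourfolds \cite{And96}, in Hodge level at most one \cite{JL17} and for sextic surfaces \cite{JL18}. For large $n$ and $d$, Lawrence and Venkatesh \cite{LV20} proved over $\bbQ$ that hypersurfaces with good reduction are not Zariski dense in moduli; see \cite{BKU23,Ji24} for refinements. Ellenberg, Lawrence and Venkatesh \cite{ELV23} showed that those of bounded height are sparse. To get from nondensity to finiteness one has to treat all subvarieties of the moduli space, and little is known about their monodromy.

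\subsection{The height inequality}
Consider the GIT quotient and its open subset of smooth hypersurfaces,
\[
 M=\{\Delta\neq0\}\;\subset\;\bar M=\Proj\bbQ[V]^{\SL_n}.
\]
A semistable form $f$ defines a point $[f]\in\bar M$. However singular a form $f$ may be, its \emph{Milnor fibre} $F_f=\{f=1\}\subset\bbC^n$ is smooth. It carries the volume form $\rd x/\rd f$, where $\rd x=\rd x_1\wedge\dots\wedge\rd x_n$.

\begin{definitionintro}
A form $f\in V(\bbC)$ is \emph{exact} if the class of $\rd x/\rd f$ in $\rH^{n-1}(F_f,\bbC)$ vanishes. The \emph{exact locus} $\cE\subset\bar M$ is the set of points $[f]$ with $f$ exact and semistable.
\end{definitionintro}

We will see that $\cE$ is a closed subset of $\bar M\smallsetminus M$ defined over $\bbQ$. Let $h$ be an ample logarithmic height on $\bar M$. Let $\lambda_{\cE,v}\ge0$ be a local height for $\cE$ at the place $v$, that is, minus the logarithm of the $v$-adic distance to $\cE$ up to a bounded function.

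\begin{theoremintro}\label{A}
There is a constant $C=C(n,d,K,\Sigma)$ such that every hypersurface $\{f=0\}$ with good reduction satisfies
\[
 h([f])\;\le\;C\Bigl(1+\sum_{v\in\Sigma}\lambda_{\cE,v}([f])\Bigr).
\]
\end{theoremintro}

With the divisor $\bar M\smallsetminus M$ in place of $\cE$ this only restates integrality. The content of the theorem is that the rest of this divisor can be ignored. By Northcott's theorem we get:

\begin{corollaryintro}
For each $v\in\Sigma$ fix a neighbourhood $N_v$ of $\cE(K_v)$ in $\bar M(K_v)$. Up to projective equivalence, only finitely many hypersurfaces with good reduction have their moduli point outside $N_v$ for all $v\in\Sigma$.
\end{corollaryintro}

This falls short of the full conjecture, since $\cE$ is not always empty (example~\ref{ex}). We do not rule out sequences that approach $\cE$ at a rate polynomial in the multiplicative height.

\subsection{Numerical condition}
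Exact forms are very singular. Recall that the \emph{minimal exponent} $\tilde\alpha(X)$ of a hypersurface $X$ is the negative of the largest root of its reduced local Bernstein--Sato polynomials \cite{Sai93}. It is infinite if $X$ is smooth, and $\min\{\tilde\alpha(X),1\}$ is the log canonical threshold.

\begin{theoremintro}\label{B}
If $X=\{f=0\}\subset\bbP^{n-1}$ satisfies $\tilde\alpha(X)\ge n/d$, then $f$ is not exact.
\end{theoremintro}

The minimal exponent is at least $1/m$ at a point of multiplicity $m$. It is at least $\rho/2$ at a double point whose quadratic part has rank $\rho$. Both bounds hold because it does not increase under restriction to a linear subspace \cite{MP20}. So an exact form has a singular point of multiplicity $>d/n$ whose quadratic part has rank $<2n/d$.

\subsection{Finiteness results}
For families whose closure misses $\cE$, no local condition remains. We give two instances. In the first one the linear forms vary freely and need not be defined over $K$.

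\begin{theoremintro}\label{C}
Let $r\ge n$ be an integer with $d>n(r-1)$. Up to projective equivalence there are only finitely many hypersurfaces with good reduction whose equation is, over $\bar K$, a sum of $r$ $d$-th powers of linear forms.
\end{theoremintro}

\begin{theoremintro}\label{D}
Let $\Lambda\subset\bbP(V)$ be a closed subvariety over $K$ all of whose geometric members $X$ satisfy $\tilde\alpha(X)>n/d$. Then only finitely many members of $\Lambda(K)$ have good reduction. The hypothesis holds for a general linear subspace of dimension at most
\[
 \max\left\{\binom{\lceil d/n\rceil+n-2}{n-1}-n,\;\binom{n-\lfloor 2n/d\rfloor}{2}\right\}.
\]
\end{theoremintro}

For fixed $n$ and large $d$, the first number is a positive proportion of $\dim V$. For cubics, the second is asymptotic to $n^2/18$. Other irreducible divisors whose complements have finitely many integral points are constructed in \cite{CGMP26}.

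\subsection{Monodromy at the boundary}
The geometric input concerns the local system $H$ with fibres $\rH^{n-1}(F_f,\bbQ)$. It lives on a finite cover $M_3\to M$ obtained by adding a level structure; see section~\ref{level}.

Let $\bar Z$ be a smooth connected complex projective variety and $Z\subset\bar Z$ the complement of a simple normal crossing divisor. Suppose we are given a morphism $Z\to M_3$ such that $Z\to M$ extends to a morphism
\[
 \psi\colon\bar Z\longrightarrow\bar M\qquad\text{with}\qquad\psi^{-1}(M)=Z.
\]
Let $\Gamma$ be the monodromy group of $H$ on $Z$. For a boundary component $E$, let $\Gamma_E\subset\Gamma$ be the image of the fundamental group of a punctured tubular neighbourhood of the part of $E$ that meets no other component.

\begin{theoremintro}\label{E}
If $\psi(E)\not\subset\cE$, then the Zariski closure of $\Gamma_E$ has smaller dimension than that of $\Gamma$.
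\end{theoremintro}

Here is the idea. Near $E$ we have smooth forms $f_t$ tending to a singular form $f_0$. The cycles on $F_{f_0}$ deform to a space $I$ of cycles on $F_{f_t}$, which is stable under $\Gamma_E$ and on which all polynomial forms have bounded periods. If the theorem fails, then $I$ is a subvariation of Hodge structure. The volume form spans a Hodge piece of an eigenspace and $f_0$ is not exact, so the volume form lies in $I$. Its cup product with any polynomial form is then bounded. But its cup product with the Hessian is a nonzero constant, while the Hessian is divisible by $t$ modulo the Jacobian ideal.

By theorem~\ref{E}, the divisor $E$ splits into arbitrarily many components in congruence covers of $Z$. The subspace theorem then shows that the proximity of integral points to $E$ is negligible compared with their height, which gives theorem~\ref{A}.

\subsection{Comparison with previous approaches}
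The method of \cite{LV20,LS20} needs large monodromy and inequalities between Hodge numbers. Theorem~\ref{E} needs neither, so it applies to every subvariety at once. In exchange we rely on the boundary being ample.

Applying the subspace theorem on an \'etale cover that splits the boundary is the idea of Corvaja and Zannier's proof of Siegel's theorem \cite{CZ02}. The estimate of section~\ref{subspace} is a simple case of those in \cite{Aut09,Lev09,RV20}. Towers of covers are used in a similar spirit in \cite{MR15,ELV23}. The relation between cup product and residues is due to Carlson and Griffiths \cite{CG80}. The threshold $n/d$ for the minimal exponent comes from Park's work on GIT stability \cite{Par25}.

\subsection*{Conventions}
Absolute values are normalized so that heights do not depend on the number field. We use local heights of closed subschemes as in \cite{Sil87}. A sequence of points on an irreducible variety is \emph{generic} if every proper closed subset contains only finitely many of its terms.

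\section{Exact forms}

In this section we describe exactness algebraically and prove theorem~\ref{B}. We work over $\bbC$. For a polynomial $g$ we write
\[
 \langle g\rangle\in\rH^{n-1}(F_f,\bbC)
\]
for the class of $g\,\rd x/\rd f$. We denote by $\iota$ the contraction with the Euler vector field.

\subsection{An algebraic criterion}

\begin{lemma}\label{criterion}
A nonzero form $f$ is exact if and only if there are polynomials $a_i$ with
\begin{equation}\label{div}
 1=\sum_i(\partial_ia_i+a_i\,\partial_if).
\end{equation}
\end{lemma}

\begin{proof}
Let $a$ be homogeneous of degree $k+1$, and let $\alpha$ be the contraction of $a\,\rd x$ with $\partial_i$. Cartan's formula reads $(k+n)\alpha=\iota\,\rd\alpha+\rd\iota\alpha$. Restricting it to $F_f$ gives
\[
 (k+n)\langle a\,\partial_if\rangle=d\,\langle\partial_ia\rangle.
\]
Hence the linear map that sends a form $g$ of degree $k$ to $(-1)^{\lfloor k/d\rfloor}\Gamma(\frac{k+n}d)\langle g\rangle$ kills the right hand side of \eqref{div}. Here $\Gamma$ is Euler's function. So \eqref{div} implies $\langle1\rangle=0$.

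Conversely, suppose that $\rd x/\rd f=\rd\beta$ on $F_f$. We may take $\beta$ algebraic and in the same eigenspace as $\rd x/\rd f$ for the scalar action of $\mu_d$. Write the points of $\{f\ne0\}$ as $\rho u$ with $\rho\in\bbC^\times$ and $u\in F_f$. Then $\eta=\rho^{n-d}\beta$ descends to $\{f\neq0\}$ and $\rd x=\rd f\wedge\rd\eta$. For large $k$ the form $f^k\eta$ is polynomial, and
\[
 f^k\rd x=D(\rd(f^k\eta))\qquad\text{where}\qquad D=\rd+\rd f\wedge.
\]
Now $D(f^j\iota\,\rd x)=((n+jd)f^j+d\cdot f^{j+1})\,\rd x$. By descending induction on $j$, the form $\rd x$ is the image under $D$ of a polynomial form. This is \eqref{div}.
\end{proof}

\subsection{Specialization}\label{spec}
The projection $\pi\colon\{(f,x)\mid f(x)=1\}\to V$ is smooth. So a compact cycle $\gamma$ on $F_{f_0}$ deforms to cycles $\gamma_f$ on $F_f$ for all $f$ near $f_0$. For every polynomial $g$, the period
\begin{equation}\label{period}
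 f\longmapsto\int_{\gamma_f}g\,\rd x/\rd f
\end{equation}
is continuous near $f_0$.

\begin{lemma}\label{closed}
The exact forms constitute a $\GL_n$-stable Zariski closed subset of $V$ defined over $\bbQ$. Hence $\cE\subset\bar M$ is closed and defined over $\bbQ$.
\end{lemma}

\begin{proof}
Over a dense open subset of any subvariety of $V$, the relative de Rham cohomology of $\pi$ is locally free and commutes with base change \cite[III.5]{Har75}. By Noetherian induction the set of exact forms is constructible. Its complement is open in the complex topology by \eqref{period}, hence Zariski open. The set is stable under $\GL_n$, and under the automorphisms of $\bbC$ by lemma~\ref{criterion}. Finally, a good quotient maps closed invariant subsets to closed subsets.
\end{proof}

\subsection{Proof of theorem~\ref{B}}
Choose $m\ge1$ such that $N=n+m$ is divisible by $d$, say $N=(k+1)d$. Let $X'\subset\bbP=\bbP^{N-1}$ be the reduced hypersurface with equation
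\[
 f'=f(x)+y_1^d+\dots+y_m^d.
\]
If $f$ is exact, then so is $f'$ by lemma~\ref{criterion}. We show that $f'$ is not exact.

The singular points of $X'$ are those of $X\subset\{y=0\}$. The Thom--Sebastiani theorem for minimal exponents \cite{Sai94} gives
\[
 \tilde\alpha(X')=\tilde\alpha(X)+m/d\ge k+1.
\]
By \cite{Sai93}, the Hodge filtration of $\cO_\bbP(*X')$ therefore satisfies $F_j=\cO((j+1)X')$ for $0\le j\le k$. So the complex
\[
 \Omega^{N-1-k}_\bbP(X')\longrightarrow\dots\longrightarrow\Omega_\bbP^{N-2}(kX')\longrightarrow\Omega_\bbP^{N-1}((k+1)X')
\]
is a step of the Hodge filtration on the de Rham complex of $\cO_\bbP(*X')$. By strictness \cite{Sai90}, its hypercohomology injects into the cohomology of $\bbP\smallsetminus X'$.

By Bott's formula the terms of the complex have no higher cohomology. The penultimate term, which is present for $k\ge1$, has no sections since $kd\le N-3$. So the section $\iota(\rd x\wedge\rd y)/f'^{\,k+1}$ of the last term has a nonzero class on $\bbP\smallsetminus X'$. Its pullback to the finite \'etale cover $F_{f'}$ is a multiple of the volume form. Hence $f'$ is not exact.\qed

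\begin{example}\label{ex}
Semistable exact forms exist. Let $q=xz-y^2$. The vector field $8x\partial_x+y\partial_y-6z\partial_z$ kills $q^3z$ and has divergence $3$, so $q^3z$ is exact. With $s=x^2/q$, the map
\[
 (x,y,z)\longmapsto(x,\;y+sx,\;z+2sy+s^2x)
\]
is an automorphism of $\{q\neq0\}$ that preserves $q$ and the volume form. It pulls $q^3z$ back to $qg$, where $g=zq^2+2x^2yq+x^5$ is Yoshihara's quintic \cite{Yos79}. So $qg$ is exact.

The quintic is irreducible and has no point of multiplicity $>2$. Its order with respect to any linear coordinates of weights $0\le a\le b$ is therefore at most $\min\{5a,2b\}\le5(a+b)/3$. By the Hilbert--Mumford criterion $g$ is semistable. Since $q$ is semistable too, so is $qg$.
\end{example}

\section{Proof of theorems~\ref{C} and~\ref{D}}

In this section we deduce the two finiteness results from theorems~\ref{A} and~\ref{B}. On a closed subset of $\bar M$ disjoint from $\cE$ the functions $\lambda_{\cE,v}$ are bounded. By theorem~\ref{A}, such a subset contains only finitely many moduli points of hypersurfaces with good reduction.

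\subsection{Proof of theorem~\ref{C}}
We view $f\in V$ as a linear functional on the differential operators of order $d$ with constant coefficients, that is, on $\rH^0(\check\bbP,\cO(d))$ for the dual projective space $\check\bbP$. Let $W\subset V$ be the set of $f$ that factor through $\rH^0(R,\cO(d))$ for some subscheme $R\subset\check\bbP$ of length $r$; compare \cite{BB14}. It is $\GL_n$-stable and contains all sums of $r$ powers.

For every such $R$ and every $e\ge r-1$, the restriction
\begin{equation}\label{restr}
 \rH^0(\check\bbP,\cO(e))\longrightarrow\rH^0(R,\cO(e))
\end{equation}
is surjective. So $W$ is the image of a subbundle of the trivial bundle with fibre $V$ on the Hilbert scheme, and is therefore closed. A good quotient separates disjoint closed invariant subsets. It thus suffices to show that no semistable $f\in W$ is exact.

Suppose that $f\in W$ has multiplicity $\ge r$ at a point $p$. This means $\partial_p^{d-r+1}f=0$, where we regard $\partial_p$ as a section of $\cO(1)$ on $\check\bbP$. By \eqref{restr} with $e=r-1$, the functional $f$ vanishes on the components of $R$ where $\partial_p$ is invertible. On the other components $\partial_p^r=0$. Hence $\partial_p^rf=0$.

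Choose coordinates with $p=(0:\dots:0:1)$. Then $f$ has degree at most $r-1$ in $x_n$. For the weights $(1,\dots,1,1-n)$, all its monomials have weight at least $d-n(r-1)>0$. So $f$ is unstable.

Thus a semistable $f\in W$ has multiplicity at most $r-1$ everywhere. Its minimal exponent is at least $1/(r-1)>n/d$, and theorem~\ref{B} applies.\qed

\subsection{Proof of theorem~\ref{D}}
A hypersurface with $\tilde\alpha(X)>n/d$ is GIT stable \cite{Par25}. So we get a morphism $\Lambda\to\bar M$, which is finite because it pulls an ample line bundle back to an ample one. The semistable forms above a stable point make up a single orbit. By theorem~\ref{B} the image of $\Lambda$ therefore misses $\cE$, and the first claim follows.

Put $m=\lceil d/n\rceil$. The forms with a point of multiplicity $\ge m$ have codimension at least $\binom{m+n-2}{n-1}-(n-1)$. All other forms have $\tilde\alpha>n/d$.

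Put $\kappa=n-1-\lfloor2n/d\rfloor$. The forms with a singular point whose quadratic part has corank $\ge\kappa$ have codimension at least $1+\binom{\kappa+1}2$. Again all other forms have $\tilde\alpha>n/d$.

A general linear subspace of the stated dimension avoids one of these two loci.\qed

\section{Hodge theory of Milnor fibres}

In this section we recall the variation of Hodge structure on the cohomology of the Milnor fibres and prove two facts about the Hessian. Let $U=\{\Delta\ne0\}\subset V$.

\subsection{The Hodge filtration}\label{hodge}
For $f\in U$, the Milnor fibre is the complement of $X=\{f=0\}$ in the smooth hypersurface $Y=\{f=x_0^d\}\subset\bbP^n$. So the groups $\rH^{n-1}(F_f,\bbZ)$ form a local system $H_\bbZ$ of free abelian groups on $U$. The group $\mu_d$ acts on it by scaling $x$.

The local system $H=H_\bbZ\otimes\bbQ$ is the direct sum of two pure polarized variations of Hodge structure. Its invariant part is $\rH^{n-2}_{\rm prim}(X)(-1)$, and the complementary summand is $\rH^{n-1}_{\rm prim}(Y)$. Let $Q$ be the orthogonal sum of the two polarizations. It is flat, nondegenerate and $\mu_d$-invariant.

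Let $H(j)\subset H_\bbC$ be the eigenspace for the character $\zeta\mapsto\zeta^j$, and put
\[
 P_k=\{\langle g\rangle\mid g\text{ homogeneous of degree }k\}\subset H(k+n).
\]
Let $J_f=(\partial_1f,\dots,\partial_nf)$ be the Jacobian ideal. By Griffiths \cite{Gri69} and Steenbrink \cite{Ste77}, the spaces $P_k$ with $k$ in a fixed class modulo $d$ are the steps of the Hodge filtration of the corresponding eigenspace. Moreover $g\mapsto\langle g\rangle$ induces isomorphisms
\begin{equation}\label{jac}
 (\bbC[x]/J_f)_k\;\simeq\;P_k/P_{k-d}.
\end{equation}
The Jacobian ring vanishes above the degree $\sigma=n(d-2)$. In this degree it is the line spanned by the Hessian determinant $\Hess(f)$.

In particular $P_0=\bbC\langle1\rangle$ is a line, so smooth forms are not exact. This line is the smallest nonzero step of the Hodge filtration of $H(n)$, while $P_{\sigma-d}$ is the largest proper step for $H(-n)$. The form $Q$ puts these two filtered spaces in duality. So for $g$ homogeneous of degree $\sigma$ we have
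\begin{equation}\label{orth}
 Q(\langle1\rangle,\langle g\rangle)=0\iff g\in J_f.
\end{equation}

\subsection{The Hessian}
The first fact is a special case of the cup product formula in \cite{CG80}.

\begin{lemma}\label{constant}
The function $c(f)=Q(\langle1\rangle,\langle\Hess(f)\rangle)$ is a nonzero constant on $U$.
\end{lemma}

\begin{proof}
Both classes are algebraic sections of de Rham cohomology, so $c$ is a regular function on $U$. It has no zeros by \eqref{orth}. As $\Delta$ is irreducible, $c$ is a constant multiple of a power of $\Delta$.

Scaling by $\lambda^{-1/d}$ identifies $F_f$ with $F_{\lambda f}$. It pulls $g\,\rd x/\rd(\lambda f)$ back to $\lambda^{-(k+n)/d}g\,\rd x/\rd f$ for $g$ of degree $k$. Since $\Hess(\lambda f)=\lambda^n\Hess(f)$, the function $c$ is homogeneous of degree
\[
 -n/d+n-(\sigma+n)/d=0.\qedhere
\]
\end{proof}

The second fact is also known \cite{Spo89}; we include the short proof.

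\begin{lemma}\label{hessian}
If $\Delta(f)=0$, then $\Hess(f)\in J_f$.
\end{lemma}

\begin{proof}
Write $\partial_if=\sum_ja_{ij}x_j$. The matrix $(a_{ij})$ defines a map from the Koszul complex of the $\partial_if$ to that of the $x_j$. In top degree this map is $\det(a_{ij})$. The second complex is a resolution, so any two choices of the matrix give homotopic maps. Hence $\det(a_{ij})$ modulo $J_f$ does not depend on the choice.

Euler's formula gives one choice with determinant $(d-1)^{-n}\Hess(f)$. On the other hand, we may assume that $(0:\dots:0:1)$ is a singular point. Then $J_f\subset(x_1,\dots,x_{n-1})$, and there is a choice whose last column is zero.
\end{proof}

\subsection{Level structures}\label{level}
For $m\ge3$, let $U_m\to U$ be the finite \'etale cover parametrizing bases of $H_\bbZ/mH_\bbZ$. It is defined over $\bbQ$ by \'etale cohomology, and the action of $\GL_n$ lifts to it.

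The stabilizer of $f\in U$ in $\GL_n$ is finite. It acts faithfully on the fibre of $H$, because $\langle1\rangle,\langle x_1\rangle,\dots,\langle x_n\rangle$ are linearly independent by \eqref{jac}. By Minkowski's lemma it acts faithfully modulo $m$. So $\GL_n$ acts freely on the affine variety $U_m$, and
\[
 U_m\longrightarrow M_m:=U_m/\GL_n
\]
is a principal bundle. The variation $H$ descends to $M_m$. The map $M_m\to M$ is finite, and $M_m\to M_3$ is finite \'etale whenever $3$ divides $m$.

\section{Monodromy at the boundary: Proof of theorem~\ref{E}}

We keep the notation of theorem~\ref{E}. Let $G$ be the identity component of the Zariski closure of $\Gamma$. We suppose that the Zariski closure of $\Gamma_E$ contains $G$ and derive a contradiction. Let $Z'\to Z$ be the connected finite \'etale cover with monodromy group $\Gamma\cap G$.

\subsection{A semistable model}
Over a finite extension of $\bbC(Z')$, the generic point of $Z$ lifts to $U_3$ and so gives a smooth form. Extend the valuation of $E$ to this field. We apply semistable reduction in geometric invariant theory \cite[lemma 5.3]{Mum77}. After a further finite extension and a linear change of variables, the form has integral coefficients and semistable reduction.

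Spreading out, we obtain a smooth variety $B$, a smooth irreducible divisor $E'\subset B$ and morphisms
\[
 B\longrightarrow\bar Z\qquad\text{and}\qquad B\longrightarrow V,\quad b\longmapsto f_b
\]
with the following properties:
\begin{itemize}
\item the first morphism is generically finite and dominant, and $E'$ dominates $E$;
\item $B\smallsetminus E'$ maps to $Z'$, and the two pullbacks of $H$ to it agree;
\item each $f_b$ is semistable, and $[f_b]$ is the image of $b$ in $\bar M$.
\end{itemize}
For $b\in E'$ the form $f_b$ is singular. Since $\psi(E)\not\subset\cE$, we may shrink $B$ so that $f_b$ is never exact.

Let $\Gamma_{E'}$ be the monodromy group of a punctured tubular neighbourhood of $E'$. Over a dense open subset of $E$, such a neighbourhood is a finite cover of the corresponding one for $E$. So $\Gamma_{E'}$ has finite index in $\Gamma_E$, and its Zariski closure contains $G$.

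Choose a smooth algebraic curve in $B$ transversal to $E'$, with local parameter $t$ at a point of intersection. We write $f_t$ for the forms along this curve.

\subsection{The cycles that survive}
For small $t\ne0$, consider the specialization map of section~\ref{spec},
\[
 \mathrm{sp}\colon\rH_{n-1}(F_{f_0},\bbQ)\longrightarrow\rH_{n-1}(F_{f_t},\bbQ).
\]
Identify the target with the fibre $H_t$ by means of $Q$, and let $I\subset H_t$ be the image. It is stable under $\mu_d$.

By Poincar\'e duality, $\mathrm{sp}$ is the generization map of the constructible sheaf $R^{n-1}\pi_!\bbQ$ on $V$. We may assume that $B$ was shrunk, before choosing the curve, so that this sheaf is locally constant along $E'$. Then $I$ is stable under $\Gamma_{E'}$, hence under $G$. It therefore extends to a local subsystem of $H$ on $Z'$, again denoted $I$.

\begin{lemma}\label{subvhs}
The local system $I$ is a subvariation of Hodge structure of $H$.
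\end{lemma}

\begin{proof}
As $I$ is stable under $\mu_d$, it suffices to treat $I'=I\cap H'$ for each of the two pure summands $H'$ of $H$. The complex $R\pi_!\bbQ$ underlies a complex of mixed Hodge modules \cite{Sai90}. So $\mathrm{sp}$ is a morphism of mixed Hodge structures when its target carries the limit mixed Hodge structure at $t=0$. Hence $I'$ is a mixed Hodge substructure of $H'_{\lim}$.

Let $A$ be the algebra of endomorphisms of the local system $H'$ on $Z'$. By the theorem of the fixed part \cite{Sch73}, it is a Hodge structure and $A\otimes H'\to H'$ is a morphism of variations. The subspace
\[
 \mathfrak a=\{a\in A\mid a(H')\subset I'\}
\]
is the kernel of the morphism of mixed Hodge structures $A\to\Hom(H'_{\lim},H'_{\lim}/I')$. So it is a Hodge substructure. The local system $H'$ is semisimple \cite[4.2.6]{Del71}, so $\mathfrak a$ contains a projector onto $I'$. Thus $I'$ is the image of the morphism of variations $\mathfrak a\otimes H'\to H'$.
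\end{proof}

\subsection{End of the proof}
By lemma~\ref{subvhs} the form $Q$ is nondegenerate on $I$, and the orthogonal projection onto $I$ respects the Hodge filtration. It also commutes with $\mu_d$, so it preserves the line $P_0=\bbC\langle1\rangle$.

Since $f_0$ is not exact, the volume form has a nonzero period on some cycle of $F_{f_0}$. By \eqref{period} the period stays nonzero for small $t$. So $\langle1\rangle$ is not orthogonal to $I$, and therefore
\[
 \langle1\rangle\in I_\bbC.
\]

Choose cycles on $F_{f_0}$ whose deformations $\gamma_1,\dots,\gamma_e$ form a flat basis of $I$. Let $(q^{ij})$ be the constant matrix, inverse to a Gram matrix of $Q$ in this basis, for which
\[
 Q(u,u')=\sum_{i,j}q^{ij}Q(u,\gamma_i)\,Q(u',\gamma_j)\qquad\text{for all }u\in I_\bbC,\ u'\in H_\bbC.
\]
For every polynomial $g$ we then have on $F_{f_t}$
\[
 Q(\langle1\rangle,\langle g\rangle)=\sum_{i,j}q^{ij}\int_{\gamma_i}\frac{\rd x}{\rd f_t}\int_{\gamma_j}\frac{g\,\rd x}{\rd f_t}.
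\]
By \eqref{period} this stays bounded as $t\to0$.

Now $f_0$ is singular. By lemma~\ref{hessian} we can write $\Hess(f_0)=\sum_ia_i\,\partial_if_0$ with $a_i$ homogeneous. Then
\[
 \Hess(f_t)=\sum_ia_i\,\partial_if_t+t\,g_t,
\]
where $g_t$ is a form of degree $\sigma$ whose coefficients are holomorphic in $t$. From \eqref{orth} we get
\[
 c(f_t)=t\,Q(\langle1\rangle,\langle g_t\rangle)=O(|t|).
\]
This contradicts lemma~\ref{constant}.\qed

\section{The subspace theorem: Proof of theorem~\ref{A}}\label{subspace}

We now return to the number field $K$. We use the subspace theorem of Schmidt and Schlickewei in the following form \cite[ch.~7]{BG06}. Let $k$ be a number field and $S$ a finite set of places. For each $w\in S$ let $T_{w,1},\dots,T_{w,l}$ be linearly independent hyperplanes in $\bbP^{l-1}_k$. Then all $y\in\bbP^{l-1}(k)$ outside a finite union of hyperplanes satisfy
\begin{equation}\label{schmidt}
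 \sum_{w\in S}\sum_{j=1}^l\lambda_{T_{w,j},w}(y)\le(l+1)\,h(y)+O(1).
\end{equation}

\subsection{Reduction to a generic sequence}
We may take $h$ to be the height of an embedding of $\bar M$ by integral invariants of a common degree, one of which is a power of $\Delta$. Let $D$ be the hyperplane section defined by this power.

For a closed subscheme $Y$, write $m_Y$ for the sum of its local heights over all places above $\Sigma$. Hypersurfaces with good reduction satisfy
\begin{equation}\label{integral}
 h=m_D+O(1).
\end{equation}

Suppose that theorem~\ref{A} fails. Then there is a sequence $f_i\in U(\cO_{K,\Sigma})$ with
\begin{equation}\label{absurd}
 h_i:=h([f_i])\longrightarrow\infty\qquad\text{and}\qquad m_\cE([f_i])=o(h_i).
\end{equation}
For each $m$, the cover $U_m\to U$ extends to a finite \'etale cover after inverting finitely many primes. By Hermite's theorem, all preimages of all the $f_i$ in $U_m$ are defined over a single number field, which depends on $m$. In what follows we enlarge the ground field freely.

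Choose lifts of the $f_i$ to $U_3$, and let $z_i\in M_3$ be their images. Passing to a subsequence, we may assume that $(z_i)$ is generic in a geometrically irreducible subvariety of $M_3$. Its dimension $s$ is positive by \eqref{absurd}.

Normalize the closure of the image of this subvariety in $\bar M$ in the function field of the subvariety, and resolve singularities. We obtain $Z\subset\bar Z$ and $\psi$ as in theorem~\ref{E}, defined over a number field. After dropping finitely many terms, $(z_i)$ is a generic sequence of rational points of $Z$. The line bundle $L=\psi^*\cO(D)$ is big and globally generated, and the $z_i$ have height $h_i+O(1)$ with respect to it.

\subsection{Splitting the boundary}

\begin{lemma}\label{small}
Let $E$ be a boundary component with $\psi(E)\not\subset\cE$. Then $m_E(z_i)=o(h_i)$.
\end{lemma}

\begin{proof}
\emph{Step 1: The covers.} For $m$ a power of $3$, let $Z_m$ be a geometrically connected component of $Z\times_{M_3}M_m$. It is a Galois cover of $Z$ whose group is the reduction of $\Gamma$ modulo $m$. Let $\varphi\colon\bar Z_m\to\bar Z$ be the normalization of $\bar Z$ in $Z_m$.

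The number $r$ of irreducible components of $\varphi^{-1}(E)$ is the index of the reduction of $\Gamma_E$ in the Galois group. If $r$ were bounded as $m$ grows, the $3$-adic closure of $\Gamma_E$ would have finite index in that of $\Gamma$. The two Zariski closures would then have the same dimension. So $r$ is unbounded by theorem~\ref{E}.

The branch locus has simple normal crossings, so $\bar Z_m$ is locally a quotient of a Kummer cover. Hence $\varphi^{-1}(E)$ is locally irreducible, and
\[
 \varphi^*E=E_1+\dots+E_r
\]
with pairwise disjoint Cartier divisors $E_j$. They may be nonreduced, and the Galois group permutes them transitively.

\medskip
\emph{Step 2: Sections with high vanishing.} Fix an integer $R\ge1$. Choose an ample divisor $A$ on $\bar Z$ such that $A$, $A-L$ and $A+E$ are globally generated. For $k\to\infty$ we have
\[
 l:=h^0(\bar Z_m,k\varphi^*L)\sim\deg(\varphi)\,\frac{(L^s)}{s!}\,k^s.
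\]
Since the $E_j$ are disjoint, $\cO(E_j)$ and $\varphi^*\cO(E)$ agree on $E_j$. So the sections that vanish on $RkE_j$ form a subspace of codimension at most
\[
 \sum_{b=0}^{Rk-1}h^0\bigl(E_j,\varphi^*(kL-bE)\bigr)\le Rk\cdot h^0\bigl(E_j,(R+1)k\,\varphi^*A\bigr).
\]
For the inequality, multiply by a general section of the globally generated bundle $(R+1)kA-kL+bE$.

By Galois symmetry, $(E_j\cdot\varphi^*A^{s-1})=\deg(\varphi)(E\cdot A^{s-1})/r$. The codimension is therefore at most
\[
 \left(\frac{sR(R+1)^{s-1}(E\cdot A^{s-1})}{r\,(L^s)}+o(1)\right)l.
\]
Choose first $m$ and then $k$ so large that this is at most $l/2$. For each $j$ we then get a basis $\mathcal B_j$ of $\rH^0(\bar Z_m,k\varphi^*L)$ in which at least $l/2$ elements vanish on $RkE_j$.

\medskip
\emph{Step 3: Approximation.} Lift the $z_i$ to points $y_i\in Z_m$. These points and the data of step 2 can all be taken over one number field. Let $S$ be the set of its places above $\Sigma$. As the $E_j$ are disjoint, for $w\in S$ we have
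\[
 \lambda_{\varphi^*E,w}(y_i)=\max_j\lambda_{E_j,w}(y_i)+O(1).
\]
Split the sequence into finitely many parts such that, on each part, the maximum is attained at an index $j(w)$ independent of $i$.

Map $\bar Z_m$ to $\bbP^{l-1}$ by the complete linear system $|k\varphi^*L|$. The image lies in no hyperplane and the sequence $(y_i)$ is generic. So \eqref{schmidt}, with the bases $\mathcal B_{j(w)}$, applies to all but finitely many terms. Local heights of effective divisors are bounded below, so we obtain
\[
 \frac l2\,Rk\cdot m_E(z_i)\le(l+1)\,k\,h_i+O(1).
\]
Thus $m_E(z_i)\le4h_i/R+O(1)$. Since $R$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Conclusion}
The divisor $\psi^*D$ is a combination of boundary components $E$. If $\psi(E)\not\subset\cE$, then $m_E(z_i)=o(h_i)$ by lemma~\ref{small}. If $\psi(E)\subset\cE$, then
\[
 m_E(z_i)\le m_\cE([f_i])+O(1)=o(h_i)
\]
by \eqref{absurd}. Summing over $E$ and using \eqref{integral}, we find $h_i=o(h_i)$, which is absurd. This proves theorem~\ref{A}.\qed

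\end{document}
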